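# The $p$-rank of the class group of $\mathbf Q(N^{1/p})$: irregular primes and densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N\equiv1\pmod p$ be prime and let $r_K$ be the $p$-rank of the class group of $K=\mathbf Q(N^{1/p})$. We sharpen the upper bound of Schaefer and Stubley for $r_K$. We remove the regularity hypotheses from that bound and from their partial converse to the Calegari–Emerton theorem. We also prove their prediction that for $p=5$ the values $r_K=1,2,3$ have densities $4/5$, $4/25$, $1/25$. This follows from an unconditional equidistribution theorem for a spin symbol in $\mathbf Q(\zeta_p)$, valid for every regular $p\ge5$.

## 1. Introduction

Throughout, $p\ge5$ and $N\equiv1\pmod p$ are primes. Densities are natural densities among such $N$. An element of $\mathbf F_N^\times$ is called a *residue* if it is a $p$th power.

Let $F=\mathbf Q(\zeta)$ with $\zeta=\zeta_p$. Let $G=\{\sigma_a\}$ be its Galois group, $\omega$ the Teichmüller character, and $A$ the $p$-class group of $F$. A superscript $(j)$ denotes the $\omega^j$-eigenspace, and $r_j$ is the rank of $A^{(j)}$. Put
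$$I=\{1,3,\dots,p-4\},\qquad \rho_i=r_{-i}+r_{1+i}.$$
Then $A$ has rank $r_F=\sum_{i\in I}\rho_i$. For $i\in I$ and $z\in\mathbf F_N^\times$ of order $p$, put
$$M_i=\prod_{k=1}^{N-1}\prod_{a=1}^{k-1}k^{a^i},\qquad U_i=\prod_{a=1}^{p-1}(1-z^a)^{a^{p-2-i}}.$$
Whether $U_i$ is a residue does not depend on $z$.

### Previous results

Calegari and Emerton [CE] proved that $r_K\ge2$ if Merel's number $\prod_{k\le (N-1)/2}k^k$ is a residue. This happens exactly when $M_1$ is a residue [SS, §5.2]. Improving on Lecouturier [Le], Schaefer and Stubley [SS, Theorems 1.1.1–1.1.4] proved
$$r_K\le r_F+p-2-2\mu,\qquad \mu=\#\{i\in I:\ r_{-i}=0,\ M_i\text{ is a non-residue}\},\tag{1}$$
together with the following statements.

- If $p$ is regular and $r_K\ge2$, then some $M_i$ is a residue.
- For $p=5$ one has $1\le r_K\le3$. Moreover $r_K\ge2$ if and only if $M_1$ is a residue, and $r_K=3$ if and only if $M_1$ and $(\sqrt5-1)/2$ are both residues.
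- For $p=7$, one has $r_K\ge2$ if and only if $M_1$ or $M_3$ is a residue.

From numerical data they predicted the densities $4/5$, $4/25$, $1/25$ for $p=5$ [SS, Appendix A.1]. The later paper [AGKNS] studies the Galois closure of $K$ using the numbers $U_i$, and still records the density $4/5$ as a prediction. I know of no earlier proof, for any $p\ge5$, that a specified value of $r_K$ occurs infinitely often.

### New results

**Theorem A.** *Let $p\ge5$ be any prime, regular or not. Then*
$$r_K\le1+\sum_{i\in I}b_i,\qquad b_i=\begin{cases}0&\text{if }M_i\text{ is a non-residue},\\ 1&\text{if }M_i\text{ is a residue and }U_i\text{ is not},\\ 2+\rho_i&\text{if both are residues}.\end{cases}\tag{2}$$
*In particular, if $r_K\ge2$ then some $M_i$ is a residue.*

*If $r_{-i}=1$, then $M_i$ is a non-residue for a set of $N$ of density $(1-1/p)^2$. For these $N$ the bound (2) is smaller than (1) by at least $3$.*

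Since $1+\sum_i(2+\rho_i)=r_F+p-2$, the bound (2) always implies (1). For $p=37$ it is strictly better for more than $94\%$ of all $N$. For regular $p$, (2) can be extracted from [SS, §5], so the new case is that of irregular $p$.

**Theorem B.**

1. *For $p=5$, the values $r_K=1,2,3$ have densities $\frac45,\frac4{25},\frac1{25}$. Moreover, for some $\delta>0$,*
$$\#\{N\le X:r_K=1\}=\tfrac45\,\pi(X;5,1)+O(X^{1-\delta}).$$
2. *For $p=7$, $M_3$ is a residue with density $\frac17$. Hence $r_K\ge2$ with lower density at least $\frac17$.*
3. *For every regular $p$, one has $r_K\le(p-3)/2$ with lower density at least $(1-1/p)^{(p-1)/2}>0.6$.*

By Merel's criterion [Me], part 1 also shows that Mazur's cuspidal $5$-Eisenstein Hecke algebra of level $N$ has rank one with density $4/5$.

Theorem B rests on the next result. Fix a primitive root $g$ modulo $p$, with $1<g<p$. If $p$ is regular, then $B_{1,\omega^i}=\frac1p\sum_{a=1}^{p-1}a\,\omega(a)^i$ is a $p$-adic unit for $i\in I$. Define, modulo $p$th powers,
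$$\mathcal M=\prod_{i\in I}M_i^{c_i},\qquad c_i\equiv\frac{g^{-i}+g^{1+i}}{B_{1,\omega^i}}\pmod p .$$
We write $(\frac{\cdot}{\cdot})$ for the $p$th power residue symbol of $F$ and $\mathbf N$ for the absolute norm.

**Theorem C.** *Let $p\ge5$ be regular. There is $\delta=\delta(p)>0$ such that, for every ray class character $\psi$ of $F$ and every $a\not\equiv0\pmod p$,*
$$\sum_{N\le X}\ \sum_{\mathfrak n\mid N}\psi(\mathfrak n)\Big(\frac{\mathcal M}{\mathfrak n}\Big)^a\ll_{p,\psi}X^{1-\delta}.$$

We show that $(\frac{\mathcal M}{\mathfrak n})$ is a spin symbol, in the sense of Friedlander, Iwaniec, Mazur and Rubin [FIMR], for an automorphism of order $p-1$. Their equidistribution theorem is unconditional in degree $3$. In higher degree it assumes a conjecture on short character sums, as does [KM].

The main new idea, in §4, avoids such a conjecture. Instead of summing along lines in one direction, we use many directions and keep only the lines on which the modulus factors well. We then show that these lines cover the lattice evenly.

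We do not prove joint equidistribution of all the $M_i$. The exact densities for $p\ge7$ remain open.

## 2. Proof of Theorem A

Let $h(j)$ be the dimension of the Selmer group $H^1_\Sigma(\mathbf F_p(j))$ of [SS]. This group consists of the classes in $H^1(G_{\mathbf Q},\mathbf F_p(j))$ that are unramified outside $N$, trivial at $p$, and trivial over $\mathbf Q_N(N^{1/p})$. The following hold for all $p$ and $i\in I$:
$$r_K\le1+\sum_{i\in I}\big(h(-i)+h(1+i)\big),\qquad h(j)\le1+r_j,\tag{3}$$
$$h(1+i)\le h(-i)\le h(1+i)+1.\tag{4}$$
Here (3) is [SS, Theorem 1.2.1 and Corollary 2.3.4]. For (4), let $h^*(j)\ge h(j)$ be the dimension obtained by dropping the condition at $p$. Then [SS, Theorem 2.3.6] gives $h(-i)=h^*(1+i)$ and $h^*(-i)=h(1+i)+1$.

Put $\mathcal O=\mathbf Z[\zeta]$. Let $\epsilon_i$ be the $\omega^{1+i}$-component of $1-\zeta$. It lies in $(\mathcal O^\times\otimes\mathbf Z_p)^{(1+i)}\cong\mathbf Z_p$ and generates the cyclotomic units there. We use two consequences of the Mazur–Wiles theorem ([MW]; see also [Wa, Chapter 15]):
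$$|A^{(-i)}|\sim B_{1,\omega^i},\qquad |A^{(1+i)}|=\big[(\mathcal O^\times\otimes\mathbf Z_p)^{(1+i)}:\epsilon_i^{\mathbf Z_p}\big].\tag{5}$$
Here $\sim$ means equality up to a $p$-adic unit.

Fix a prime $\mathfrak n\mid N$ of $F$, with valuation $v$ and completion $\mathbf Q_N$. Define $\log:\mathbf Q_N^\times\to\mathbf F_p$ by $\log N=0$ and by $(\frac x{\mathfrak n})=\zeta^{\log x}$ for units $x$. Let $\mathcal E=\mathcal O[1/N]^\times\otimes\mathbf Z_p$, and let $A_N$ be the $p$-class group of $\mathcal O[1/N]$.

**Lemma 1.** *Let $j\not\equiv0\pmod{p-1}$. Then $h(j)=0$ if and only if $A_N^{(j)}=0$ and $\log$ is nonzero on $\mathcal E^{(j)}$.*

*Proof.* By restriction to $F$ and class field theory, a class in $H^1(G_{\mathbf Q},\mathbf F_p(j))$ is a $G$-equivariant homomorphism from the idele class group of $F$ to $\mathbf F_p(j)$. As $j\not\equiv0$, it is trivial at the prime above $p$ as soon as it is unramified there. The norm group of $\mathbf Q_N(N^{1/p})$ is $N^{\mathbf Z}\mathbf Q_N^{\times p}=\ker\log$.

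Take the quotient of the idele class group by the archimedean components, by the local units away from $N$, and by $N^{\mathbf Z}\mathbf Q_N^{\times p}$ at each prime above $N$. If $\mathcal C$ is its $p$-part, then $h(j)$ is the rank of $\mathcal C^{(j)}$. Since $G$ permutes the primes above $N$ simply transitively, there is an exact sequence
$$\mathcal E^{(j)}\xrightarrow{\ \log\ }\mathbf F_p\to\mathcal C^{(j)}\to A_N^{(j)}\to0.\qquad\square$$

For $i\in I$ the global units have trivial $\omega^{-i}$-component. So there is also an exact sequence
$$0\to\mathcal E^{(-i)}\xrightarrow{\ v\ }\mathbf Z_p\to A^{(-i)}\to A_N^{(-i)}\to0.\tag{6}$$
The next lemma is a $p$-adic version of a construction in [Le] and [SS, §5.1].

**Lemma 2.** *There is $\mathcal G_i\in\mathcal E^{(-i)}$ with $v(\mathcal G_i)=B_{1,\omega^i}$ and $\log\mathcal G_i=\log M_i$.*

*Proof.* Put $f=(N-1)/p$, $\varpi=1-\zeta_N$ and $\tau_a=\sum_{k=1}^{N-1}(\frac k{\mathfrak n})^{-a}\zeta_N^k$. We have $\varpi^{N-1}=-N(1+O(\varpi))$, so $\log$ extends to $\mathbf Q_N(\zeta_N)^\times$ with $\log\varpi=0$. Stickelberger's congruence [SS, Lemma 5.1.6] states that
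$$\tau_a=\pm\frac{\varpi^{af}}{(af)!}\,(1+O(\varpi))\qquad(1\le a<p).$$
Thus $v(\tau_a)=a/p$ and $\log\tau_a=-\log((af)!)$.

The element $y=\tau_1^g/\tau_g$ lies in $\mathcal O[1/N]^\times$, and $\sigma_ay=\tau_a^g/\tau_{ag}$. Hence $y_i=\prod_a(\sigma_ay)^{\omega(a)^i}$ lies in $\mathcal E^{(-i)}$, and
$$v(y_i)=(g-\omega(g)^{-i})B_{1,\omega^i},\qquad \log y_i=-(g-g^{-i})\sum_{a=1}^{p-1}a^i\log((af)!).$$
The last sum equals $-\log M_i$ by [SS, Lemma 5.2.1]. The number $g-\omega(g)^{-i}$ is a $p$-adic unit, because $i\not\equiv-1\pmod{p-1}$. Raise $y_i$ to the inverse of this unit. $\square$

**Proposition 3.** *For every $p\ge 5$ and $i\in I$, we have $h(-i)=0$ if and only if $M_i$ is a non-residue.*

*Proof.* Let $u$ generate $\mathcal E^{(-i)}$. By (6), $v(u)\sim|A^{(-i)}|/|A_N^{(-i)}|$. By (5) and Lemma 2, $\mathcal G_i=u^c$ with $c\sim|A_N^{(-i)}|$. So $\log M_i=c\log u$ is nonzero exactly when $A_N^{(-i)}=0$ and $\log u\ne0$. Apply Lemma 1. $\square$

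*Proof of Theorem A.* By (3), it suffices for (2) to show that $h(-i)+h(1+i)\le b_i$.

If $M_i$ is a non-residue, both terms vanish by Proposition 3 and (4).

If $U_i$ is a non-residue, take $z=\zeta\bmod\mathfrak n$. Then $\log\epsilon_i=-\log U_i\ne0$. Hence $\epsilon_i$ is not a $p$th power, and $A^{(1+i)}=0$ by (5). Lemma 1 gives $h(1+i)=0$, and (4) gives $h(-i)\le1$.

The remaining case follows from (3). This proves (2).

Now suppose $A^{(-i)}$ is cyclic of order $p^s>1$. We work in the $\omega^{-i}$-components of $F^\times\otimes\mathbf Z_p$ and of the ideal group tensored with $\mathbf Z_p$. Fix $\mathfrak c$ generating $A^{(-i)}$ and write $\mathfrak c^{p^s}=(\beta)$. Then $\beta$ is not a $p$th power.

The group $A_N^{(-i)}$ vanishes exactly when $\mathfrak n$ is inert in the unramified extension of $F$ with group $A^{(-i)}/p$. In that case the component of $\mathfrak n$ is $\mathfrak c^t(x)$ with $t\in\mathbf Z_p^\times$, and we may take $u=\beta^tx^{p^s}$. For all but finitely many $N$, we then have $\log u\ne0$ exactly when $\mathfrak n$ is inert in $F(\beta^{1/p})$.

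These two extensions of degree $p$ are distinct, since $G$ acts on their groups by $\omega^{-i}$ and $\omega^{1+i}$. Chebotarev's theorem gives the density $(1-1/p)^2$. For such $N$ the index $i$ contributes $2+\rho_i\ge3$ to (1) and $0$ to (2). $\square$

## 3. The invariant $\mathcal M$ is a spin

From now on $p$ is regular, $n=p-1$, $\sigma=\sigma_g$ and $\mathfrak p=(1-\zeta)$. Residue symbols are $0$ when their entries are not coprime. For $0\neq q\in\mathcal O$ and $\gamma\in\mathcal O$ prime to $p$, the reciprocity law reads
$$\Big(\frac q\gamma\Big)=\varepsilon_q(\gamma)\prod_{\mathfrak l\mid q,\ \mathfrak l\ne\mathfrak p}\Big(\frac\gamma{\mathfrak l}\Big)^{v_{\mathfrak l}(q)}.\tag{7}$$
Here $\varepsilon_q(\gamma)\in\mu_p$ is the Hilbert symbol at $\mathfrak p$. For fixed $q$ it depends only on $\gamma\bmod p^2$, since $1+p^2\mathcal O_{\mathfrak p}$ consists of $p$th powers.

We recall Kummer's reciprocity law for ideals. Let $\mathcal U=\mathcal O_{\mathfrak p}^\times/\mathcal O_{\mathfrak p}^{\times p}$. Its eigenspaces are lines, except for $\mathcal U^{(1)}=\langle\zeta,u_0\rangle$, where $F_{\mathfrak p}(u_0^{1/p})/F_{\mathfrak p}$ is unramified. By regularity, $\mathcal O^\times/\mathcal O^{\times p}$ injects into $\mathcal U$. Its image is spanned by $\zeta$ and the $\mathcal U^{(j)}$ with $j$ even and $j\not\equiv0$. A $G$-stable complement is
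$$\mathcal L=\mathcal U^{(0)}\oplus\langle u_0\rangle\oplus\bigoplus_{j\text{ odd},\ j\not\equiv1}\mathcal U^{(j)}.$$
The Hilbert symbol pairs $\mathcal U^{(j)}$ only with $\mathcal U^{(1-j)}$, and $u_0$ is orthogonal to all units. So the symbol is trivial on $\mathcal L\times\mathcal L$.

Fix a positive multiple $\nu\equiv1\pmod p$ of the class number of $F$. For an ideal $\mathfrak a$ prime to $p$, let $\langle\mathfrak a\rangle$ be a generator of $\mathfrak a^\nu$ whose class lies in $\mathcal L$. It is unique up to $p$th powers of units. Put $(\frac{\mathfrak a}{\mathfrak b})=(\frac{\langle\mathfrak a\rangle}{\mathfrak b})$. This symbol is bimultiplicative and $G$-equivariant, and it is symmetric by (7). Define
$$\operatorname{spin}(\mathfrak a)=\Big(\frac{\sigma\mathfrak a}{\mathfrak a}\Big),\qquad[\alpha]=\Big(\frac{\sigma\alpha}{\alpha}\Big).$$
Both are set to $0$ on arguments not prime to $p$.

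We have $\langle(\alpha)\rangle=u\alpha^\nu$, where the unit $u$ is determined modulo $p$th powers by $\alpha\bmod p^2$. By (7),
$$\operatorname{spin}((\alpha))=[\alpha]\cdot(\text{a root of unity depending only on }\alpha\bmod p^2).\tag{8}$$

**Proposition 4.** *For $\mathfrak n\mid N$ we have $\operatorname{spin}(\mathfrak n)=(\frac{\mathcal M}{\mathfrak n})^{-1}$.*

*Proof.* Put $\pi=\langle\mathfrak n\rangle$, $x(a)=\log\sigma_a\pi$ and $\hat x(j)=\sum_aa^jx(a)$. For $a\ne1$,
$$\Big(\frac{\sigma_a\mathfrak n}{\mathfrak n}\Big)=\Big(\frac{\mathfrak n}{\sigma_a\mathfrak n}\Big)=\Big(\frac{\sigma_a^{-1}\mathfrak n}{\mathfrak n}\Big)^a.$$
Thus $x(a)=a\,x(a^{-1})$ for all $a$, which gives $\hat x(j)=\hat x(-1-j)$. In particular $\hat x(-1)=\hat x(0)=\log N^\nu=0$.

For $i\in I$, the element $\prod_a(\sigma_a\pi)^{\omega(a)^i}$ of $\mathcal E^{(-i)}$ has valuation $\nu$. By (6) it equals $\mathcal G_i^{\nu/B_{1,\omega^i}}$. Hence $\hat x(i)=\log M_i/B_{1,\omega^i}$. Fourier inversion gives
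$$x(g)=-\sum_{j\bmod p-1}\hat x(j)g^{-j}=-\sum_{i\in I}(g^{-i}+g^{1+i})\hat x(i)=-\log\mathcal M.\qquad\square$$

## 4. Cancellation of spins in boxes

Identify $\mathcal O$ with $\mathbf Z^n$ using a fixed basis, and let $|\cdot|$ be the sup norm. Write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to $\mathbf Z$. A function is *$1$-bounded* if its absolute value is at most $1$. Implied constants may depend on $p$.

**Proposition 5.** *There is $\delta_1=\delta_1(p)>0$ with the following property. Let $\mathcal B\subset[-H,H]^n$ be a box, and let $\Phi:\mathcal O\to\mathbf C$ be $1$-bounded and periodic modulo a positive integer $m\le H^{1/5}$. Then*
$$\sum_{\alpha\in\mathcal B}\Phi(\alpha)[\alpha]\ll H^{n-\delta_1}.$$

We first need a form of the $q$-van der Corput method of Heath-Brown [HB] and Graham–Ringrose [GR].

**Lemma 6.** *Let $k\ge1$. Let $Q$ be squarefree and prime to $p$, with $H^{1/4}\le Q\le H^{7/4}$. Let $\chi=\prod_{\ell\mid Q}\chi_\ell$, where $\chi_\ell$ is a character of order $p$ modulo the prime $\ell$. Let $\phi_1,\dots,\phi_k$ be $1$-bounded functions on $\mathbf Z$ with periods $d_1,\dots,d_k\le H^{3/4}$, each prime to $Q$. Then, for every interval $\mathcal I$ of length at most $3H$,*
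$$S:=\sum_{t\in\mathcal I}\chi(t)\phi_1(t)\cdots\phi_k(t)\ll_kH^{1-\delta_0},\qquad\delta_0=\frac1{17k\,2^k}.$$

*Proof.* Put $R=\lceil H^{1/(8k)}\rceil$. Let $f$ be $1$-bounded and supported on an interval of length at most $3H$. Then
$$R\sum_tf(t)\phi_i(t)=\sum_t\phi_i(t)\sum_{h=1}^Rf(t+hd_i).$$
Since $Rd_i\ll H$, the Cauchy–Schwarz inequality gives
$$\Big|\frac1H\sum_tf(t)\phi_i(t)\Big|^2\ll\frac1R+\max_{1\le h<R}\Big|\frac1H\sum_tf(t)\overline{f(t+hd_i)}\Big|.$$
Differencing preserves the periods of the other factors. Applying the inequality $k$ times therefore gives
$$\Big|\frac SH\Big|^{2^k}\ll\frac1R+\frac1H\Big|\sum_{t\in\mathcal I'}\ \prod_{E\subset\{1,\dots,k\}}\chi^{(-1)^{|E|}}\Big(t+\sum_{i\in E}h_id_i\Big)\Big|\tag{9}$$
for some $1\le h_i<R$ and some interval $\mathcal I'\subset\mathcal I$. Here $\chi^{-1}$ means $\bar\chi=\chi^{p-1}$.

The factor of the summand at $\ell\mid Q$ is $\chi_\ell$ evaluated at a polynomial with at most $2^k$ distinct roots. The multiplicities of these roots, taken modulo $p$, are the coefficients of
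$$\prod_i(1-x^{h_id_i})\in\mathbf F_p[x]/(x^\ell-1).$$
If $\ell\nmid h_1\cdots h_k$, this element does not vanish at a primitive $\ell$th root of unity in $\overline{\mathbf F}_p$. So some multiplicity is prime to $p$. Weil's bound then shows that the complete sum modulo $\ell$, with any additive twist, is at most $2^k\sqrt\ell$ in absolute value. At the other primes we use the bound $\ell$.

As $h_1\cdots h_k\le H^{1/8}$, all twisted complete sums modulo $Q$ are $\ll Q^{1/2}H^{1/16+o(1)}$. By completion, the sum in (9) is
$$\ll(H/Q+\log Q)\,Q^{1/2}H^{1/16+o(1)}\ll H^{15/16+o(1)}.$$
The lemma follows. $\square$

*Proof of Proposition 5.* Let $\eta>0$ be sufficiently small in terms of $p$, and assume $H$ is large. Put
$$L=H^\eta,\qquad J=\lfloor L^{1/n}\rfloor,\qquad P=H^{1/4},\qquad D=P^{4n-5}=H^{n-5/4},\qquad\kappa=\frac1{4(n-1)}.$$
Write $s(\alpha)=1_{\mathcal B}(\alpha)\Phi(\alpha)[\alpha]$.

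**Step 1: directions.** Choose $\lambda_1,\dots,\lambda_J\in\mathcal O$ with $|\lambda_j|\le L$, each of prime norm exceeding $L$, such that any $n$ of them are linearly independent. This can be done greedily. The prime ideal theorem for the principal class gives $\gg L^n/\log L$ candidates. At each stage we exclude at most $J^{n-1}$ proper subspaces, each containing $O(L^{n-1})$ candidates.

Define the linear maps
$$q_j(\alpha)=\lambda_j\,\sigma\alpha-\alpha\,\sigma\lambda_j.$$
Since $\sigma$ generates $G$ and $\lambda_j$ is a primitive vector, the kernel of $q_j$ on $\mathcal O$ is $\mathbf Z\lambda_j$.

**Step 2: weights.** Consider the ideals $\mathfrak d$ whose norm is a product of $4n-5$ distinct primes in $(P,2P]$. Their number is $\gg D(\log H)^{-4n}$ and $\ll D$. A nonzero element of size $O(H^2)$ is divisible by only $O(1)$ of them.

Put $Z=(D/L)^{1/(n-1)}$. Discard every $\mathfrak d$ that divides a nonzero element of size at most $Z$ in some $q_j(\mathcal O)$. Each $q_j(\mathcal O)$ lies in a hyperplane, so only $O(JZ^{n-1})=O(JD/L)$ ideals are discarded. (This way of handling short vectors is familiar from work of Daniel and of Maynard on values of forms.) Let $\mathcal D$ be the set of remaining ideals. Then
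$$(\log H)^{-4n}\ll W:=\sum_{\mathfrak d\in\mathcal D}\frac1{\mathbf N\mathfrak d}\ll1.$$

For $\mathfrak d\in\mathcal D$ let $\Gamma_{j,\mathfrak d}=\{\alpha\in\mathcal O:q_j(\alpha)\in\mathfrak d\}$. Some basis vector has nonzero image under $q_j$. That image has norm $O(L^n)<P$, so it generates the additive group $\mathcal O/\mathfrak d\cong\mathbf Z/\mathbf N\mathfrak d$. Hence $\Gamma_{j,\mathfrak d}$ has index $\mathbf N\mathfrak d$.

Project $\Gamma_{j,\mathfrak d}$ orthogonally onto $\lambda_j^\perp$. The image is a lattice of rank $n-1$ and covolume $O(D)$. The map $q_j$ factors through this projection and has operator norm $O(L)$. So nonzero vectors of the image have length $\gg Z/L$. By Minkowski's second theorem, the image has a basis of vectors of length $\ll D(L/Z)^{n-2}=L^{n-1}Z$. Lifting this basis and adjoining $\lambda_j$, we obtain
$$\Gamma_{j,\mathfrak d}\text{ has a basis of vectors of length}\ll Y:=L^nH^{1-\kappa}.\tag{10}$$

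Put $w_j(\alpha)=\#\{\mathfrak d\in\mathcal D:\alpha\in\Gamma_{j,\mathfrak d}\}$ for $\alpha\notin\mathbf Z\lambda_j$, and put $w_j=0$ on $\mathbf Z\lambda_j$. Then $w_j(\alpha+\lambda_j)=w_j(\alpha)$, and $w_j\ll1$ on $\mathcal B'=[-2H,2H]^n$.

**Step 3: cancellation on the weighted lines.** With $\delta_0$ as in Lemma 6 for $k=4n-4$, we claim that
$$\sum_\alpha s(\alpha)w_j(\alpha)\ll H^n/L+LH^{n-\delta_0}.\tag{11}$$
Write $\lambda=\lambda_j$. The terms with $\lambda\mid\alpha$ contribute $O(H^n/L)$. The box $\mathcal B$ meets $O(LH^{n-1})$ cosets of $\mathbf Z\lambda$. So it suffices to bound the remaining terms by $O(H^{1-\delta_0})$ on each coset $\alpha+\mathbf Z\lambda$ where $w_j\neq0$.

Put $q=q_j(\alpha)\ne0$ and $\gamma=\alpha+t\lambda$. The condition $\gamma\in\mathcal B$ confines $t$ to an interval of length at most $2H$. Since $q\equiv\lambda\,\sigma\gamma\pmod\gamma$, for $\gamma$ prime to $p$ we have
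$$1_{\lambda\nmid\gamma}\,[\gamma]=\Big(\frac q\gamma\Big)\overline{\Big(\frac\lambda\gamma\Big)}.$$
Applying (7) to both symbols gives
$$1_{\lambda\nmid\gamma}\,\Phi(\gamma)[\gamma]=\phi(t)\prod_{\mathfrak l\mid q,\ \mathfrak l\ne\mathfrak p}\Big(\frac{\alpha+t\lambda}{\mathfrak l}\Big)^{v_{\mathfrak l}(q)}.\tag{12}$$
Here $\phi$ is $1$-bounded with period $m_1=p^2m\mathbf N\lambda\le P$. A factor with $\mathfrak l$ above the rational prime $\ell$ has period $\ell$ in $t$.

Choose $\mathfrak d\in\mathcal D$ dividing $q$, and write $\mathbf Nq=dd'$ with $d=\mathbf N\mathfrak d$. Then $d'\ll L^nH^{5/4}$, so $d'\le H^{4/3}<d$. As $d$ is squarefree, some prime $\ell_0\mid d$ does not divide $d'$. Put
$$Q=\ell_0\prod_{\ell\,\|\,d',\ \ell\nmid dm_1}\ell,\qquad d''=\prod_{\ell^2\mid d'}\ell .$$
Then $H^{1/4}\le Q\le H^{7/4}$ and $d''\le H^{2/3}$.

Each $\ell\mid Q$ divides $\mathbf Nq$ exactly once and does not divide $p\mathbf N\lambda$. So exactly one prime $\mathfrak l$ above $\ell$ occurs in (12). It has norm $\ell$ and exponent $1$, and $\lambda$ is invertible modulo $\mathfrak l$. Up to a constant root of unity, the product of these factors is $\chi(t+c)$, where $c\in\mathbf Z$ and $\chi$ is as in Lemma 6.

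Every other prime dividing $\mathbf Nq$ divides $m_1$, $d''$ or $d/\ell_0$. So the rest of (12) is a product of $4n-4$ functions, each $1$-bounded, whose periods are $m_1$, $d''$ and the $4n-6$ primes dividing $d/\ell_0$. These periods are at most $H^{3/4}$ and are prime to $Q$. Lemma 6 applies, and (11) follows.

**Step 4: removing the weights.** Put $f_j=(w_j-W)1_{\mathcal B'}$. We claim that
$$\frac1J\sum_{j=1}^J\Big|\sum_\alpha s(\alpha)f_j(\alpha)\Big|\ll J^{-1/2}H^n+L^{5n+2}H^{n-\kappa}.\tag{13}$$

Write $\hat f(\theta)=\sum_\alpha f(\alpha)e(\theta\cdot\alpha)$. Let $T=\lfloor H/L\rfloor$ and $\Psi(x)=T^{-1}\sum_{0\le t<T}e(tx)$. For $\alpha\in\mathcal B$ and $0\le t<T$ we have $f_j(\alpha+t\lambda_j)=f_j(\alpha)$. Averaging over $t$ gives
$$\sum_\alpha s(\alpha)f_j(\alpha)=\int_{(\mathbf R/\mathbf Z)^n}\hat s(\theta)\,\overline{\hat f_j(\theta)}\,\Psi(\theta\cdot\lambda_j)\,d\theta.$$
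Let $\mathfrak M$ be the set of $\theta$ such that $\|\theta\cdot\lambda_j\|\le L/T$ for at least $n$ values of $j$.

*Outside $\mathfrak M$.* Here $\sum_j|\Psi(\theta\cdot\lambda_j)|^2\le n+J/L^2\ll1$. By Cauchy–Schwarz and Parseval, the contribution to (13) is
$$\ll\frac1J\Big(\sum_j\|f_j\|_2^2\Big)^{1/2}\|s\|_2\ll J^{-1/2}H^n.$$

*On $\mathfrak M$.* Any $n$ of the $\lambda_j$ define a surjective, hence measure-preserving, endomorphism of the torus. Therefore
$$\operatorname{meas}\mathfrak M\le J^n(2L/T)^n\ll L^{2n+1}H^{-n}.$$
By Cramer's rule, each $\theta\in\mathfrak M$ has the form
$$\theta=a/u+\theta',\qquad a\in\mathbf Z^n,\quad u\in\mathbf Z,\quad 1\le u\ll L^n,\quad|\theta'|\ll L^{n+1}/H.$$

Fix $\Gamma=\Gamma_{j,\mathfrak d}$ and $d=\mathbf N\mathfrak d$. Since $u<P$, we have $(u,d)=1$, and so
$$\mathbf Z^n/u\Gamma\cong\mathbf Z^n/u\mathbf Z^n\times\mathbf Z^n/\Gamma.$$
By (10), we can tile $\mathbf R^n$ with fundamental parallelepipeds of $u\Gamma$, each of volume $u^nd$ and diameter $O(uY)=O(H)$. On each tile, the function $(1_\Gamma(\alpha)-1/d)\,e(a\cdot\alpha/u)$ has sum zero, and its absolute values sum to at most $2u^n$.

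There are $O(H^n/(u^nd))$ tiles inside $\mathcal B'$. On each of them $e(\theta'\cdot\alpha)$ varies by $O(uY|\theta'|)$. A further $O(H^{n-1}uY/(u^nd))$ tiles meet the boundary of $\mathcal B'$. Hence
$$\sum_{\alpha\in\mathcal B'}\Big(1_\Gamma(\alpha)-\frac1d\Big)e(\theta\cdot\alpha)\ll\frac{H^n}d\,uY\Big(|\theta'|+\frac1H\Big)\ll\frac{L^{3n+1}H^{n-\kappa}}d.$$

Now sum over $\mathfrak d\in\mathcal D$. Setting $w_j=0$ on $\mathbf Z\lambda_j$ changes the result by $O(HD)=O(H^{n-1/4})$. So $\hat f_j\ll L^{3n+1}H^{n-\kappa}$ on $\mathfrak M$. Together with $\hat s\ll H^n$ and the bound for $\operatorname{meas}\mathfrak M$, this proves (13).

**Conclusion.** On $\mathcal B$ we have $W=w_j-f_j$ for every $j$. By (11) and (13),
$$W\Big|\sum_\alpha s(\alpha)\Big|\ll H^n\big(L^{-1}+LH^{-\delta_0}+J^{-1/2}+L^{5n+2}H^{-\kappa}\big).$$
The constants $\delta_0$ and $\kappa$ do not depend on $\eta$. So for small $\eta$ every term saves a power of $H$. Since $W\gg(\log H)^{-4n}$, the proposition follows. $\square$

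## 5. Proofs of Theorems B and C

We use Vinogradov's sieve in the following form ([FIMR, Proposition 5.2]; see also [KM, §2]). Let $a(\mathfrak a)$ be a $1$-bounded function on ideals, and let $0<\vartheta,\theta<1$. Suppose that for every $\varepsilon>0$,
$$\sum_{\mathbf N\mathfrak a\le X,\ \mathfrak d\mid\mathfrak a}a(\mathfrak a)\ll X^{1-\vartheta+\varepsilon}\tag{14}$$
uniformly in $\mathfrak d$, and
$$\sum_{\mathbf N\mathfrak a\le X}\ \sum_{\mathbf N\mathfrak b\le Y}x_{\mathfrak a}y_{\mathfrak b}\,a(\mathfrak a\mathfrak b)\ll(X^{-\theta}+Y^{-\theta})(XY)^{1+\varepsilon}\tag{15}$$
for all $1$-bounded coefficients. Then the sum of $a$ over prime ideals of norm at most $X$ is $\ll X^{1-\vartheta\theta/(2+\theta)+\varepsilon}$.

In each ideal class fix a prime ideal $\mathfrak c$ above a completely split prime. Regard $\psi$ as a character modulo an integer $m_0$ divisible by $p^2$ and by every $\mathbf N\mathfrak c$. This changes $\psi$ at only finitely many primes. We take $a(\mathfrak a)=\psi(\mathfrak a)\operatorname{spin}(\mathfrak a)$.

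We use the standard parametrization of ideals [La, Chapter VI]. There is a fixed region $\mathcal F\subset[-1,1]^n$ with Lipschitz boundary that has the following property. For a suitable $H\asymp X^{1/n}$, the map $\alpha\mapsto\alpha\mathfrak c^{-1}$ is $2p$-to-one from $\mathfrak c\cap H\mathcal F$ onto the integral ideals of norm at most $X$ in the class of $\mathfrak c^{-1}$. In a grid of cubes of side $\Delta$, with $1\le\Delta\le H$, the cubes meeting the boundary of $H\mathcal F$ contain $O(H^{n-1}\Delta)$ lattice points. If $\xi$ is a ray class character modulo $\mathfrak f$, then $\alpha\mapsto\xi(\alpha\mathfrak c^{-1})$ is periodic on $\mathfrak c$ modulo $\mathfrak f\mathfrak c$.

For ideals prime to $p$, §3 gives
$$\operatorname{spin}(\mathfrak a\mathfrak b)=\operatorname{spin}(\mathfrak a)\operatorname{spin}(\mathfrak b)\,\Theta(\mathfrak a,\mathfrak b),\tag{16}$$
where
$$\Theta(\mathfrak a,\mathfrak b)=\Big(\frac{\sigma\mathfrak a}{\mathfrak b}\Big)\Big(\frac{\sigma\mathfrak b}{\mathfrak a}\Big)=\Big(\frac{\mathfrak b}{\sigma\mathfrak a}\Big)\Big(\frac{\mathfrak b}{\sigma^{-1}\mathfrak a}\Big)^g.$$
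The function $\Theta$ is symmetric and bimultiplicative. If $\beta\equiv1\pmod{p^2}$, we may take $\langle(\beta)\rangle=\beta^\nu$, so
$$\Theta(\mathfrak a,(\beta))=\Big(\frac\beta{\sigma\mathfrak a}\Big)\Big(\frac\beta{\sigma^{-1}\mathfrak a}\Big)^g.\tag{17}$$
Thus $\Theta(\mathfrak a,\cdot)$ is a ray class character to a modulus dividing $p^2\mathbf N\mathfrak a$.

**Proof of (14).** Fix a class and write $\mathfrak a\mathfrak c=(\alpha)$. If $\psi(\mathfrak a)\neq0$, then $\operatorname{spin}(\mathfrak c)\Theta(\mathfrak c,\mathfrak a)\ne0$. So (8) and (16) give
$$a(\mathfrak a)1_{\mathfrak d\mid\mathfrak a}=\Phi(\alpha)[\alpha],$$
where $\Phi$ is $1$-bounded, supported on $\mathfrak c$, and periodic modulo $m=m_0^2\mathbf N\mathfrak d$.

If $m>H^{1/5}$, use the trivial bound $X/\mathbf N\mathfrak d\ll_\psi X^{1-1/(5n)}$. Otherwise take $\Delta=H^{1-\delta_1/(n+1)}$ and apply Proposition 5 to each cube inside $H\mathcal F$. The total is
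$$\ll(H/\Delta)^nH^{n-\delta_1}+H^{n-1}\Delta\ll H^{n-\delta_1/(n+1)}.$$
This proves (14) with some $\vartheta=\vartheta(p)>0$.

**Proof of (15) with $\theta=1/(6n)$.** This follows the method of [FIMR]. All ideals here are prime to $p$. By (16) and symmetry, it suffices to bound
$$S=\sum_{\mathbf N\mathfrak a\le X}\sum_{\mathbf N\mathfrak b\le Y}x_{\mathfrak a}y_{\mathfrak b}\Theta(\mathfrak a,\mathfrak b)\qquad\text{for }X\le Y.$$

Let $\xi=\Theta(\mathfrak a_1,\cdot)\overline{\Theta(\mathfrak a_2,\cdot)}$, where $\mathbf N\mathfrak a_1,\mathbf N\mathfrak a_2\le X$. It has a modulus $\mathfrak f$ dividing $p^2\mathbf N(\mathfrak a_1\mathfrak a_2)$.

Suppose that a prime $\ell$ divides $\mathbf N(\mathfrak a_1\mathfrak a_2)$ exactly once. Let $\mathfrak l\mid\mathfrak a_1\mathfrak a_2$ be the corresponding prime ideal. Then $\ell$ splits completely, and $\sigma\mathfrak l\ne\sigma^{-1}\mathfrak l$ because $n\ge4$. By (17) and the Chinese remainder theorem, $\xi((\beta))\ne1$ for some $\beta\in\mathcal O$ prime to $\mathfrak f$. Multiplication by $\beta$ permutes $\mathfrak c/\mathfrak f\mathfrak c$, so $\xi(\alpha\mathfrak c^{-1})$ has mean zero. Using cubes of side $p^2\mathbf N(\mathfrak a_1\mathfrak a_2\mathfrak c)$, we obtain
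$$\sum_{\mathbf N\mathfrak b\le V}\xi(\mathfrak b)\ll X^2V^{1-1/n}.$$
(If the side exceeds $H\asymp V^{1/n}$, this bound is trivial.) The remaining pairs have $\mathbf N(\mathfrak a_1\mathfrak a_2)$ squarefull, and there are $O(X^{1+\varepsilon})$ of them.

Put $k=3n$ and $V=Y^k$. By Hölder's inequality and multiplicativity,
$$|S|^k\ll X^{k-1}\sum_{\mathfrak a}\Big|\sum_{\mathfrak b}y_{\mathfrak b}\Theta(\mathfrak a,\mathfrak b)\Big|^k=X^{k-1}\sum_{\mathbf N\mathfrak b\le V}y'_{\mathfrak b}\sum_{\mathfrak a}x'_{\mathfrak a}\Theta(\mathfrak a,\mathfrak b),$$
with $|x'_{\mathfrak a}|=1$ and $y'_{\mathfrak b}\ll V^\varepsilon$. Cauchy–Schwarz in $\mathfrak b$ gives
$$|S|^k\ll X^{k-1}V^{1/2+\varepsilon}\big(X^{1+\varepsilon}V+X^4V^{1-1/n}\big)^{1/2}\ll X^{k-1/2}V^{1+2\varepsilon},$$
since $V^{1/n}\ge X^3$. This proves (15).

**Proof of Theorem C.** The sieve gives a power saving for the sum of $\psi(\mathfrak n)\operatorname{spin}(\mathfrak n)$ over prime ideals. Primes of degree greater than one contribute $O(X^{1/2})$. By Proposition 4, this is Theorem C for the exponent $-1$.

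Since $\mathcal M$ is represented by a rational integer, $(\frac{\mathcal M}{\sigma_b\mathfrak n})=(\frac{\mathcal M}{\mathfrak n})^b$. The other exponents follow on replacing $\psi$ by $\psi\circ\sigma_b^{-1}$. $\square$

**Proof of Theorem B.** Let $u_1,\dots,u_t\in F^\times$ be independent modulo $p$th powers. The symbols $(\frac{u_j}{\cdot})$ are ray class characters. By Theorem C, Chebotarev's theorem and orthogonality, the vector
$$\Big(\Big(\frac{\mathcal M}{\mathfrak n}\Big),\Big(\frac{u_1}{\mathfrak n}\Big),\dots,\Big(\frac{u_t}{\mathfrak n}\Big)\Big)\tag{18}$$
is equidistributed in $\mu_p^{t+1}$. Each $N$ lies below exactly $p-1$ primes $\mathfrak n$, and all the conditions used below depend only on $N$.

1. For $p=5$ take $g=2$. Then $g^{-1}+g^2\equiv2\pmod5$, so $\mathcal M$ is a residue exactly when $M_1$ is. The fundamental unit $u_1=(\sqrt5-1)/2$ is not a fifth power in $F$. By (18), the events "$M_1$ is a residue" and "$u_1$ is a residue" are independent, each with density $1/5$. The criterion of [SS] recalled in §1 gives the three densities. Theorem C with $\psi=1$ gives the error term.

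2. For $p=7$ take $g=3$. Then $g^{-1}+g^2\equiv0$ and $g^{-3}+g^4\equiv3\pmod7$. So $\mathcal M$ is a residue exactly when $M_3$ is, and this has density $1/7$. For these $N$, the criterion of [SS] gives $r_K\ge2$.

3. By (5) and regularity, the $\epsilon_i$ are not $p$th powers. They lie in distinct eigenspaces, so they are independent modulo $p$th powers. By (18), $\mathcal M$ and all the $U_i$ are simultaneously non-residues with density $(1-1/p)^{(p-1)/2}>e^{-1/2}>0.6$. For these $N$ every $b_i$ is at most $1$ and at least one $b_i$ is $0$. Theorem A gives $r_K\le|I|=(p-3)/2$. $\square$
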